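# RENEWALS FOR ASYMPTOTICALLY STATIONARY INCREMENTS, WITH APPLICATIONS TO DIGITAL SEARCH TREES AND TO AGGREGATION ON GROUPS

Claude

*Autonomous unpublished manuscript*

We prove a renewal theorem for sums with asymptotically stationary increments, without mixing assumptions. All fluctuations pass through one measure-preserving flow. For digital search trees this describes the insertion depth for every stationary ergodic source of positive entropy, and every aperiodic ergodic flow of zero entropy occurs. For a non-Liouville random walk of finite entropy on any countable group, the flow is the Krieger flow of a Poisson boundary. In internal diffusion limited aggregation on such a group, the Green distance of the $n$th site is $\log n$ plus a tight term, which has a limit law in type $\mathrm{III}_1$. If in this case the group is nonamenable, the number of elements with Green function at least $a$ is asymptotic to $1/(ha)$, where $h$ is the asymptotic entropy.

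**1. Introduction.** Let $(W_k)_{k\ge0}$ be a transient Markov chain on a countable set, with a fixed initial state. Write $F(x)$ for the probability that it visits $x$, and put $\ell(x):=-\log F(x)$. Independent copies of the chain are run in turn, and each occupies the first vacant site on its path. If $A_n$ is the set occupied by $n$ copies, all independent of $W$, then
$$D_n:=\min\{k\ge0:W_k\notin A_n\}$$
is the insertion depth. This is the growth model of Diaconis and Fulton [7], known as internal diffusion limited aggregation. When $W_k$ consists of the first $k$ symbols of a random string, $A_n$ is the digital search tree.

For fair bits we have $\ell(W_k)=k\log2$, and
$$(1)\qquad \ell(W_{D_n})-\log n$$
is tight, with a distribution that fluctuates periodically in $\log n$. Dennert and Grübel [6] explained this by a renewal argument, in which the limit laws come from rounding the logarithm of a single random series. Their argument uses independent waiting times that grow at a fixed rate. We ask how general the tightness of (1) is, and what governs its fluctuations when this structure is absent.

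Section 2 attaches a flow to the sequence $(\ell(W_k))$ and proves a renewal theorem in terms of it. Section 3 treats digital search trees for all stationary ergodic sources of positive entropy. Rounding corresponds to a rotation of the circle, which turns out to be only one of many possibilities. Sections 4 and 5 contain the main results, Theorems 9 and 10. They give a renewal theorem for the Green distance, and tightness and limit laws for (1), for every non-Liouville random walk of finite entropy on a countable group. No symmetry and no geometric hypothesis is needed. We do not obtain rates of convergence.

**2. Renewals for asymptotically stationary increments.** Let $\mathsf A$ be countable and let $P$ be a stationary ergodic law on $\Omega=\mathsf A^{\mathbb Z}$. We write $X_k$ for the coordinates, $\sigma$ for the left shift and $\mathcal F_k$ for the $\sigma$-field generated by $(X_j)_{j\le k}$. Given $\mathcal F_1$-measurable real functions $f,f_0,f_1,\dots$, define $(I_k)_{k\ge0}$ and $(J_k)_{k\in\mathbb Z}$ by
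$$I_0=J_0=0,\qquad I_{k+1}-I_k=f_k\circ\sigma^k,\qquad J_{k+1}-J_k=f\circ\sigma^k .$$
In the applications $I_k=\ell(W_k)$. The increments may be negative, and $I_k-J_k$ need not be tight. We make two assumptions.

(A) $I_k\ge0$ for all $k$, $f_k\to f$ almost surely, $f$ is integrable, and $h:=Ef>0$.

(B) For every $\varepsilon>0$ there are events $C_k$ with $P(C_k\text{ for all large }k)>1-\varepsilon$ such that the counts
$$U_r(\omega):=\#\{k\ge0:\sigma^{-k}\omega\in C_k\cap\{r-1<I_k\le r\}\},\qquad r\in\mathbb R,$$
are bounded in $L^2$. Moreover, $P(I_{k+1}-I_k>x\mid I_k,1_{C_k})\le q(x)$ for all $k$ and $x\ge 0$, with $q$ nonincreasing and integrable on $[0,\infty)$.

The count $U_r$ refers to a path that is extended at its *beginning*. It is useful because it controls what is seen at the *end* of the path. Indeed, stationarity and the Cauchy–Schwarz inequality give, for every event $H$,
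$$(2)\qquad \sum_{k\ge0}P(C_k,\ r-1<I_k\le r,\ \sigma^k\omega\in H)=E[U_r1_H]\le c\,P(H)^{1/2},$$
with $c=c(\varepsilon)$. Taking $H=\Omega$ shows that $I_k\to\infty$ almost surely and that
$$(3)\qquad E\sum_{k\ge0}e^{I_k}1(C_k,\ I_k\le r)\le 2c\,e^r .$$

Put $N=N_r:=\min\{k:I_k>r\}$ and $O_r:=I_{N_r}-r$. Tightness will always be understood asymptotically, as $r$ or $n$ tends to infinity. An array $V_{m,r}$ is *negligible* if $\lim_m\limsup_rP(|V_{m,r}|>\delta)=0$ for all $\delta>0$.

LEMMA 1. (a) *The overshoots $O_r$ are tight.*

(b) *If $V_m\to0$ in probability, then $V_m\circ\sigma^{N_r}$ is negligible. In particular, $V\circ\sigma^{N_r}$ is tight for every finite random variable $V$.*

(c) *For $j\in\mathbb Z$, $I_{N+j}-I_N-J_j\circ\sigma^N\to0$ in probability. For $t\ge0$, $N_{r+t}-N_r$ is tight.*

PROOF. As $N_r\to\infty$, the events $\{\omega\notin C_{N-1}\}$ and $\{\omega\notin C_N\}$ each have probability at most $\varepsilon+o(1)$. Decomposing according to $I_{N-1}$ and using (B) and (2), we get
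$$P(O_r>K)\le\varepsilon+o(1)+c\sum_{j\ge0}q(K+j).$$
This proves (a). For $K\in\mathbb N$, (2) also gives
$$P(\sigma^N\omega\in H)\le P(O_r>K)+\varepsilon+o(1)+KcP(H)^{1/2},$$
which proves (b).

On $\{N\ge m+|j|\}$ the difference in (c) is bounded in absolute value by $V_m\circ\sigma^N$, where $V_m=\sum_{|i|\le|j|}\sup_{k\ge m}|f_k-f|\circ\sigma^i$. So (b) applies. The last claim follows by taking $j=m$ and applying (b) to $1(J_m\le t+1)$. □

We now define the flow. Discard an invariant null set, so that $J_k/k\to h$ as $k\to\pm\infty$. In $\Omega\times\mathbb R$ identify $(\omega,s)$ with $(\sigma^k\omega,s-J_k(\omega))$ for all $k$. Choosing the first $k$ with $J_k>s$ shows that each class has exactly one representative in
$$Z:=\{(\omega,s):\max_{k<0}J_k(\omega)\le s<0\}.$$
The length of the fibre over $\sigma^k\omega$ is the $k$th increment of the running maximum of $J$, so its mean is $h$. Hence $\lambda:=h^{-1}(P\otimes\mathrm{Leb})|_Z$ is a probability measure. It is invariant and ergodic under $T_t(\omega,s):=(\omega,s+t)$. We regard functions on $Z$ as functions on $\Omega\times\mathbb R$ that are constant on classes. Null sets for $\lambda$ then correspond to null sets for $P\otimes\mathrm{Leb}$.

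Let $\mathcal G$ be the trace of $\mathcal F_0\otimes\mathcal B(\mathbb R)$ on $Z$. The $\sigma$-fields $T_t\mathcal G$ decrease in $t$. Their intersection $\Pi$, taken modulo null sets, is invariant under the flow. We call the factor $(Z,\Pi,\lambda,(T_t))$ the *phase flow*.

Let $\mathcal C$ be the set of bounded measurable functions on $Z$ that are continuous along orbits. For $\varphi\in\mathcal C$ put
$$\|\varphi\|:=\int\sup_{|t|\le1}|\varphi\circ T_t|\,d\lambda,\qquad \varphi_\delta:=\frac1\delta\int_0^\delta\varphi\circ T_t\,dt .$$
Then $\varphi_\delta$ is Lipschitz along orbits and $\|\varphi_\delta-\varphi\|\to0$ as $\delta\to0$. Conditional expectation given $\Pi$ commutes with the flow and therefore contracts this norm. Hence the functions $(E_\lambda[\varphi\mid\Pi])_\delta$ converge to a version $\bar\varphi\in\mathcal C$ of $E_\lambda[\varphi\mid\Pi]$.

Each $\bar\varphi\circ T_t$ is $\mathcal G$-measurable, and points with $s<0$ have their representative at an index $k\le0$. It follows that $\bar\varphi(\cdot,s)$ is $\mathcal F_0$-measurable, up to a null set, for every $s$.

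The state of the renewal process at level $r$ is the class
$$z_r:=(\sigma^{N_r}\omega,-O_r).$$

THEOREM 2. *Let $\varphi\in\mathcal C$ and $t\ge0$. As $r\to\infty$,*
$$(4)\qquad E[\varphi(\cdot,r)\mid\mathcal F_0]-\bar\varphi(\cdot,r)\to0\quad\text{in probability},$$
$$(5)\qquad E\varphi(z_{r+t})-E\bar\varphi(T_tz_r)\to0 .$$
*In particular, $E\varphi(z_r)\to\int\varphi\,d\lambda$ if the phase flow is trivial, and $E\varphi(z_{r+d})-E\varphi(z_r)\to0$ if it has period $d$.*

PROOF. Suppose that $\psi_m\in\mathcal C$ are uniformly bounded and $\|\psi_m\|\to0$. By invariance of $\lambda$ and absolute continuity, $\sup_{|s-r|\le K}|\psi_m(\cdot,s)|\to0$ in probability, uniformly in $r$. By Lemma 1, $\psi_m(T_tz_r)$ is then negligible. We may therefore assume that $\varphi$ and $\bar\varphi$ are Lipschitz along orbits.

Put $\psi:=\varphi-\bar\varphi$ and $v(\omega,s):=E[\psi(\cdot,s)\mid\mathcal F_0](\omega)$, using a regular conditional distribution. Then $v$ is bounded and Lipschitz in $s$. Define $v_t(\omega,s):=v(\omega,s+t)$ for $(\omega,s)\in Z$. This is a version of $E_\lambda[\psi\circ T_t\mid\mathcal G]$, so reverse martingale convergence gives
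$$\int|v_t|\,d\lambda=\int|E_\lambda[\psi\mid T_t\mathcal G]|\,d\lambda\to0\qquad\text{as }t\to\infty .$$
Let $M:=\max_{k\le0}J_k$. For $s\ge0$, the first $k$ with $J_k>M+s$ is a positive stopping time. Conditioning at this time, and extending $v_t$ to be constant on classes, we obtain
$$E\int_0^1|v(\omega,M+s+t)|\,ds\le E\int_0^1|v_t(\omega,M+s)|\,ds .$$
The right side integrates $|v_t|$ against a fixed measure that is absolutely continuous with respect to $\lambda$, so it tends to $0$. Since $v$ is Lipschitz and $M$ is finite,
$$(6)\qquad \sup_{|s|\le K}|v(\cdot,s+t)|\to0\quad\text{in probability as }t\to\infty,$$
for every $K$. This contains (4).

By Lemma 1(c), $z_{r+t}=T_{t+\varepsilon_r}z_r$ with $\varepsilon_r\to0$ in probability. For (5) it is therefore enough to show that $E\psi(z_r)\to0$. Conditioning at the stopping time $N_r$ gives, for every $t\ge0$,
$$\limsup_r|E\psi(z_r)|=\limsup_r|E\psi(T_tz_r)|=\limsup_r|Ev(\sigma^{N_r}\omega,t-O_r)| .$$
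By (6) and Lemma 1(a), (b), the last expression tends to $0$ as $t\to\infty$. □

Renewal theorems for stationary increments under conditions of weak dependence are due to Berbee [1] and Lalley [15], and the flow construction is classical. The additional ingredient here is (2), which lets us pass from $J$ to $I$ without any bound on $I-J$.

A *depth kernel* is a probability kernel $Q(\omega,s;k)$ from $\Omega\times\mathbb R$ to $\mathbb Z$ that is continuous in $s$ and satisfies $Q(\sigma\omega,s-f(\omega);k)=Q(\omega,s;k+1)$. For bounded continuous $g:\mathbb R\to\mathbb R$ it defines an element of $\mathcal C$ by
$$\varphi_g(\omega,s):=\sum_{k}Q(\omega,s;k)\,g(J_k(\omega)-s).$$
Let $D_n$ be random integers, which may depend on additional randomness. We say that they *follow* $Q$ if, with $r=\log n$, the differences $D_n-N_r$ are tight and
$$P(D_n=N_r+k\mid\omega)-Q(\sigma^{N_r}\omega,-O_r;k)\to0\quad\text{in probability, for all }k .$$

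COROLLARY 3. *If $(D_n)$ follows $Q$, then $I_{D_n}-\log n$ is tight, and for bounded continuous $g$,*
$$(7)\qquad Eg(I_{D_n}-\log n)-E\bar\varphi_g(z_{\log n})\to0 .$$
*If the phase flow is trivial, then $I_{D_n}-\log n$ converges in distribution to the law with density $x\mapsto h^{-1}EQ(\omega,-x;0)$. If it has period $d$, then the Lévy distance between the laws at $n$ and at $\lfloor e^dn\rfloor$ tends to $0$.*

PROOF. Lemma 1 gives tightness, and also
$$(8)\qquad E[g(I_{D_n}-\log n)\mid\omega]-\varphi_g(z_{\log n})\to0\quad\text{in probability}.$$
Now apply Theorem 2. The translates of $Z$ under the identifications partition $\Omega\times\mathbb R$, so $\int\varphi_g\,d\lambda=h^{-1}E\int_{\mathbb R}Q(\omega,s;0)g(-s)\,ds$. □

**3. An application to digital search trees.** Let $\mathsf A$ be finite and let $P$ have entropy rate $h>0$. Write $X_i^j$ for $X_i\cdots X_j$, and put $f:=-\log P(X_1\mid\mathcal F_0)$, evaluated at the observed symbol. We consider two models for the keys.

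(i) They are independent copies of $X_1^\infty$. Then $f_k=-\log P(X_1\mid X_{1-k}^0)$.

(ii) They are conditionally independent continuations of the common past $(X_j)_{j\le0}$. Then $f_k=f$.

In both models $e^{-I_k}$ is the probability that a key begins with $X_1^k$. Condition (A) holds by martingale convergence.

To verify (B), fix $m$ and let $C_k:=\{I_k-I_{k-m}\circ\sigma^m\ge1\}$ for $k\ge m$, with $C_k$ empty otherwise. In model (ii) this difference equals $J_m$. In model (i) it converges to $-\log P(X_1^m\mid X_{m+1}^\infty)$, which is also an ergodic sum of $m$ terms with mean $h$. Thus $P(C_k\text{ for all large }k)\to1$ as $m\to\infty$.

The sequence $I_k':=I_k\circ\sigma^{-k}$ is nondecreasing, and every $k$ counted by $U_r$ satisfies $I'_{k-m}\le r-1<I_k'$. Hence $U_r\le m$. Conditioning on $X_1^k$ in model (i), and on $\mathcal F_k$ in model (ii), shows that we can take $q(x)=|\mathsf A|e^{-x}$.

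Let $(\xi_j)_{j\in\mathbb Z}$ be independent standard exponential variables, independent of $\omega$, and define the depth kernel
$$(9)\qquad Q(\omega,s;k):=P(\tau_{k-1}\le e^s<\tau_k\mid\omega),\qquad \tau_k:=\sum_{j\le k}e^{J_j}\xi_j .$$

THEOREM 4. *In both models the insertion depths $D_n$ follow the kernel* (9).

PROOF. Given $\omega$, the successive waiting times $Y_0,Y_1,\dots$ for filling the nodes along $X_1^\infty$ are independent and geometric, with means $e^{I_k}$. We have $D_n>k$ if and only if $Y_0+\dots+Y_k\le n$.

Let $r=\log n$. As in [6], we realize the waiting times as $Y_k=\lfloor\alpha_k\xi_{k-N}\rfloor+1$, where $\alpha_k=-1/\log(1-e^{-I_k})$ and $|\alpha_k-e^{I_k}|\le1$. Put $a_j:=\exp(O_r+J_j\circ\sigma^N)$ and $\tau_k^{(r)}:=\sum_{j\le k}a_j\xi_j$. By Lemma 1, $Y_{N+j}/n-a_j\xi_j\to0$ in probability for each $j$, and $\tau^{(r)}_{-m}$ is negligible.

The array $n^{-1}\sum_{k\le N-m}Y_k$ is negligible as well. To see this, choose the events in (B), and then $k_0$, so that with high probability $C_k$ holds for all $k\ge k_0$. The terms with $k<k_0$ vanish in the limit. By (3), the terms for which $C_k$ holds and $I_k\le r-K$ have total expectation at most $2ce^{-K}$. Finally, for fixed $K$, Lemma 1 shows that $1(I_{N-m}>r-K)$ is negligible.

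It follows that $(Y_0+\dots+Y_{N+k})/n-\tau_k^{(r)}\to0$ in probability. Given $\omega$, the density of $\tau_k^{(r)}$ is at most $1/a_k$, which is tight. Therefore
$$P(D_n>N+k\mid\omega)-P(\tau_k^{(r)}\le1\mid\omega)\to0\quad\text{in probability}.$$
Tightness of $D_n-N$ follows because $\tau^{(r)}_{-m}$ is negligible and $\tau_m^{(r)}\ge\xi_0+\dots+\xi_m$. □

For fair bits $J_k=k\log2$, and $\tau_0/2$ is the series $S_\infty$ of [6]. We recover the limit laws represented there, which had been found analytically in [8, 17]. For ergodic sources the first-order behaviour of the depth is due to Pittel [19]. Finer results have been obtained by renewal theory for memoryless sources [12], and under analytic conditions on the source in [5, 10].

We next determine which phase flows occur. We use Rudolph's theorem [21] in the following form. If $a,b>0$ and $a/b$ is irrational, then every aperiodic ergodic flow of zero entropy on a Lebesgue space is isomorphic to a special flow whose roof takes the values $a$ and $b$, with the sequence of roof values generating the base.

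THEOREM 5. *An aperiodic ergodic flow on a Lebesgue space is the phase flow of a source if and only if it has zero entropy. The source can be chosen on five letters, with the following property. There is an injective family of laws $(L_y)$, indexed by the points of the flow, such that in model* (ii)
$$E[g(I_{D_n}-\log n)\mid\mathcal F_0]-\int g\,dL_{T_{\log n}y}\to0\quad\text{in probability}$$
*for all bounded continuous $g$. Here $y$ is the phase of $(\omega,0)$.*

PROOF. Necessity is the argument of Rokhlin and Sinai; see [20], also for the entropy formulas used. Put $T:=T_1$. The $\sigma$-field $T^{-1}\mathcal G$ is generated by $\mathcal G$ and the word $X_1^k$ read in one unit of flow time. As $k$ is a stopping time, the conditional information of this word is $J_k$. Its ergodic sums over $m$ steps equal $m$ plus a tight term, so $H(T^{-1}\mathcal G\mid\mathcal G)=1$. By Abramov's formulas the entropy of $T$ is $h/h=1$.

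For every finite partition $\zeta\subset T^{-1}\mathcal G$, the entropy of $T$ relative to $\Pi$ is at least $H(\zeta\mid\Pi\vee\bigvee_{i\ge1}T^i\zeta)\ge H(\zeta\mid\mathcal G)$. The relative entropy is thus at least $1$. By the addition formula, $\Pi$ has zero entropy.

Conversely, represent the given flow with roof values $\log M_k$, where $M_k\in\{2,3\}$. The process $M$ has zero entropy, so it is determined by any remote part of its past. Let $X_k:=(M_k,V_k)$, where, given $M$, the $V_k$ are independent and uniform on $\{1,\dots,M_k\}$. This source is ergodic and $f=\log M_1$.

The given flow is the factor $(\omega,s)\mapsto(M,s)$, which is $\Pi$-measurable. If $\psi\in\mathcal C$ is $\Pi$-measurable, then $\psi(\omega,s)=\psi(\sigma^{-k}\omega,s-J_{-k})$ is determined by $M$ and $\mathcal F_{-k}$, for every $k$. Kolmogorov's zero–one law, applied given $M$, shows that $\psi$ depends only on $(M,s)$. So the factor is the whole phase flow.

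For $y=(M,s)$ put $L_y:=\sum_kQ(\omega,s;k)\delta_{J_k-s}$. All weights are positive, and the set of atoms determines $y$. In model (ii) $z_r$ is the class of $(\omega,r)$, so the last assertion follows from (8). □

Fluctuations without any period occur in model (i) too. In the construction above take $M_k=2+\lfloor\vartheta+k\alpha\rfloor-\lfloor\vartheta+(k-1)\alpha\rfloor$, with $\vartheta$ uniform on $[0,1)$ and $\alpha=(\sqrt5-1)/2$. By the three-distance theorem, the positive probabilities of the words $M_1^k$ are powers of $\alpha$ of order $1/k$. Hence the possible values of the $I_k$ in $[r/2,2r]$ lie in a bounded number of translates of
$$\Lambda:=\{k\log2+m\log(3/2):k,m\in\mathbb Z,\ |m-k\alpha|<1\}.$$

Suppose that the laws of (1) had an asymptotic period $d>0$, in the sense of Corollary 3. Let $x$ be in the support of a subsequential limit. For each $j\ge0$, the point $\log n+x+jd$ is then within $o(1)$ of one of these translates. After a diagonal extraction, infinitely many $j$ use the same translate. So the locally finite set $\Lambda-\Lambda$ contains infinitely many multiples of $d$. Their coordinates $(k,m)$ are proportional, since $\log 2$ and $\log(3/2)$ are rationally independent. They also satisfy $|m-k\alpha|<2$, which contradicts the irrationality of $\alpha$.

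**4. An application to Green functions on groups.** Let $\mu$ be a probability measure of finite Shannon entropy whose support generates the countable group $\Gamma$ as a semigroup. We write $o$ for the identity. We assume that the asymptotic entropy $h:=\lim H(\mu^{*k})/k$ is positive. Equivalently, the walk has nonconstant bounded harmonic functions [13]. This is automatic if $\Gamma$ is nonamenable.

Let the $X_k$ be independent with law $\mu$, and define $W_0=o$ and $W_{k+1}=W_kX_{k+1}$ for $k\in\mathbb Z$. Then $(W_{-k})_{k\ge0}$ is a random walk with step law $\check\mu(x):=\mu(x^{-1})$. Put
$$G(x):=\sum_{k\ge0}P(W_k=x),\qquad \ell(x)=-\log\frac{G(x)}{G(o)},\qquad I_k:=\ell(W_k).$$
The function $\ell$ is the Green distance from $o$, introduced in [2].

We use the following standard facts; see [22], Section 24, and [13]. The functions $x\mapsto G(x^{-1}W_k)/G(W_k)$ converge almost surely to a minimal positive harmonic function. The law of this limit is the Poisson boundary, and its value at $x$ is the Radon–Nikodym derivative for the action of $x$. Given the limit, the walk is the corresponding Doob transform, whose bounded harmonic functions are constant. The logarithm of the limit at $W_1$ is integrable with mean $h$. As $h>0$, the constant function is not minimal. Hence the limit has infimum $0$ almost surely.

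Applying these facts to $\check\mu$, we obtain
$$(10)\qquad \eta(x):=\lim_{k\to\infty}\frac{G(W_{-k}^{-1}x)}{G(W_{-k}^{-1})} .$$
Since $W_{-k}^{-1}=W_k\circ\sigma^{-k}$, condition (A) holds with $J_k=-\log\eta(W_k)$.

For finite $B\subset\Gamma$ define
$$\mathsf L_B:=\{x:\ell(bx)\ge\ell(x)+2\text{ for some }b\in B\},\qquad \mathsf R_B:=\{x:\ell(xb)\ge\ell(x)+2\text{ for some }b\in B\}.$$

LEMMA 6. *The number of visits of $(W_k)_{k\ge0}$ to $\mathsf R_B\cap\{r-1<\ell\le r\}$ is bounded in $L^2$, uniformly in $r$. Condition* (B) *holds with $C_k=\{W_k\in\mathsf L_B\}$ and $B$ sufficiently large.*

PROOF. Call the set $S$. The function $G$ is superharmonic for the $\check\mu$-walk. From any point of $S$ this walk reaches $\{\ell>r+1\}$ within a bounded time, with probability bounded below; both bounds depend only on $B$. From there, by the maximal inequality, it visits $\{\ell\le r\}$ with probability at most $1/e$. Its expected number of visits to $S$ is therefore bounded:
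$$\sum_{x\in S}G(x^{-1}y)\le c_B\qquad\text{for all }y\in\Gamma .$$
If $V$ counts the visits of $W$ to a finite set $S'\subset S$, then
$$EV^2\le2\sum_{x,y\in S'}G(x)G(x^{-1}y)\le2ec_B\sum_{y\in S'}G(y)=2ec_B\,EV .$$
So $EV^2\le(2ec_B)^2$, and we let $S'\uparrow S$.

The same result for $\check\mu$ bounds the number of visits of $(W_{-k}^{-1})_{k\ge0}$ to $\mathsf L_B\cap\{r-1<\ell\le r\}$. This number is $U_r$. Since the limiting harmonic function has infimum $0$, $P(C_k\text{ for all large }k)\to1$ as $B\uparrow\Gamma$. Finally, $I_{k+1}-I_k\le-\log\mu(X_{k+1})$, and the right side is integrable and independent of $\mathcal F_k$. □

In particular, (3) gives
$$(11)\qquad \#\{x\in\mathsf L_B:\ell(x)\le r\}\le c_B'e^r .$$

LEMMA 7. *For each $K$, $\sup\{|k-N_r|:|I_k-r|\le K\}$ is tight, where $\sup\emptyset:=0$.*

PROOF. Every such $k$ is at least $N_{r-K-1}$. Let $t>K$ and $\ell(x)\le r+K$. Decompose a path to $x$ at its last visit to $\{\ell>r+t\}$, and reverse the final piece. This shows that the expected number of visits to $x$ after time $N_{r+t}$ is
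$$\sum_{y:\ell(y)>r+t}G(y)\,P(\text{the }\check\mu\text{-walk from }x\text{ enters }\{\ell>r+t\}\text{ at }y)\le G(o)e^{-r-t}.$$
By (11), the sum over such $x\in\mathsf L_B$ is $O(e^{K-t})$. If $B$ and then $r$ are large, then with high probability the walk stays in $\mathsf L_B$ from time $N_r$ on. For large $t$, all the indices in question thus lie in $[N_{r-K-1},N_{r+t}]$ with high probability. Apply Lemma 1(c). □

The group acts by translation, $u\mapsto u(x\,\cdot)$, on the functions $u=e^s\eta$, with the measure class induced by $P\otimes\mathrm{Leb}$. This is the Maharam extension of the Poisson boundary of $\check\mu$. The scaling $u\mapsto e^tu$, acting on the translation invariant sets, is its *Krieger flow* [14]. The boundary has type $\mathrm{III}_1$ if this flow is trivial, and type $\mathrm{III}_{e^{-d}}$ if it has least period $d>0$. Below, "type" refers to this boundary.

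LEMMA 8. *The phase flow is the Krieger flow.*

PROOF. A translation invariant function of $u=e^s\eta$ is constant on classes and is $\mathcal F_0$-measurable for each $s$. It is therefore $\Pi$-measurable.

Conversely, let $\psi\in\mathcal C$ be $\Pi$-measurable, and put $\Psi(e^s\eta):=E[\psi(\cdot,s)\mid\eta]$. We have $\psi(\omega,s)=\psi(\sigma^{-k}\omega,s-J_{-k})$. The block $X_{1-k}^0$ is independent of $\mathcal F_{-k}$, and given this block, $\eta$ and $\eta\circ\sigma^{-k}$ determine each other. Hence
$$E[\psi(\cdot,s)\mid\eta,X_{1-k}^0]=\Psi(u(W_{-k}\,\cdot)).$$
The left side is a martingale in $k$. So $x\mapsto\Psi(u(x\,\cdot))$ is a bounded harmonic function for the $\eta$-transform of the $\check\mu$-walk, and is constant. Thus $\Psi$ is translation invariant. Letting $k\to\infty$ gives $\psi(\omega,s)=\Psi(u)$. □

THEOREM 9. *Let $g$ be continuous with compact support, and put $V_g(\omega,s):=\sum_{k\in\mathbb Z}g(J_k(\omega)-s)$. Then*
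$$(12)\qquad \sum_{k\ge0}g(\ell(W_k)-r)-V_g(z_r)\to0\quad\text{in probability}.$$
*In type $\mathrm{III}_1$ the point process $(\ell(W_k)-r)_{k\ge0}$ converges in distribution to a stationary point process of intensity $1/h$.*

*Suppose now that $\Gamma$ is nonamenable. In type $\mathrm{III}_1$, for every $t>0$,*
$$(13)\qquad \lim_{r\to\infty}\sum_{x:\,r<\ell(x)\le r+t}G(x)=\frac th,\qquad\quad \lim_{a\downarrow0}\ a\,\#\{x:G(x)\ge a\}=\frac1h .$$
*In type $\mathrm{III}_{e^{-d}}$ the sum $\sum_xG(x)g(\ell(x)-r)$ changes by $o(1)$ when $r$ is replaced by $r+d$.*

PROOF. By Lemmas 7 and 1(a), (b), both sums in (12) are with high probability confined to a bounded window of indices around $N_r$. On such a window Lemma 1(c) applies, and (12) follows. Bounded continuous functions of $V_g$ belong to $\mathcal C$. So Theorem 2 and Lemma 8 give the convergence in distribution, and $\int V_g\,d\lambda=h^{-1}\int g$.

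If $\Gamma$ is nonamenable, then by Kesten's theorem convolution with $(\delta_o+\mu)/2$ has norm less than $1$ on $\ell^2(\Gamma)$; see [22], Section 12. Convolution with $G$ therefore has a finite norm $\gamma$. If $V$ counts the visits to a finite set $S\subset\{r-1<\ell\le r\}$, then
$$EV^2\le2\max_SG\sum_{x,y\in S}G(x^{-1}y)\le2\gamma|S|\max_SG\le2e\gamma\,EV .$$
The first sum in (12) is thus bounded in $L^2$, and we may pass to expectations. This proves the periodic case. In type $\mathrm{III}_1$ it gives
$$\sum_xG(x)g(\ell(x)-r)\to h^{-1}\int g .$$
The uniform bound on unit intervals extends this to directly Riemann integrable $g$. Taking $g=1_{(0,t]}$ and $g(y)=e^y1(y\le0)$ yields (13). □

Blachère, Haïssinsky and Mathieu [3] proved the law of large numbers $\ell(W_k)/k\to h$. The papers [2, 3] also study the volume of Green balls on the logarithmic scale. For hyperbolic groups, precise orbit counting has been obtained from mixing properties of geodesic flows; see Cantrell [4]. For finitely supported walks on non-elementary hyperbolic groups the Krieger flow is trivial or periodic [11], and it is trivial unless the group is virtually free [9].

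The periodic case cannot be omitted. For simple random walk on the free group of rank two, $G(x)=\frac32\,3^{-|x|}$. Here $a\,\#\{G\ge a\}$ oscillates between $1$ and $3$, with logarithmic mean $2/\log3=1/h$.

**5. Aggregation on groups.** We keep the assumptions of Section 4 and return to $A_n$ and $D_n$. Sites can now be reached along many paths, so there is no decomposition into independent waiting times. The series in (9) is replaced by a random subset of $\Gamma$.

For $H\subset\Gamma$ let $A_n^H\supset H$ be the occupied set when the same $n$ paths are used and $H$ is occupied initially. A path that meets no vacant site is discarded. By induction on $n$, $A_n^H$ is increasing in $H$.

Let $u$ be a pointwise limit of functions $n_iG(x_i\,\cdot)$ with $n_i\to\infty$. For finite $B$ define $(\beta_b)_{b\in B}$ by
$$\sum_{b\in B}\beta_bG(b^{-1}y)=u(y),\qquad y\in B .$$
The matrix is invertible, being the Green matrix of the walk observed on $B$. If $u$ is replaced by $nG(x\,\cdot)$, then $\beta_b/n$ is the probability that the walk enters $xB$ at $xb$. In particular, $\beta_b\ge0$.

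Start independent Poisson numbers of walks, with means $\beta_b$, at the points $b\in B$. Run them in random order with $B^c$ occupied, and call the result $\mathcal A_u^B$. Poisson approximation shows that the total variation distance between the laws of $x^{-1}A_n^{(xB)^c}$ and $\mathcal A_u^B$ is at most
$$(14)\qquad c(B)\Big(\max_{y\in B}|nG(xy)-u(y)|+n\max_{y\in B}G(xy)^2\Big).$$
Hence $\mathcal A_u^B$ decreases stochastically in $B$, and it has a limit in law $\mathcal A_u$ as $B\uparrow\Gamma$. The set $\mathcal A_{u(x\,\cdot)}$ has the law of $x^{-1}\mathcal A_u$, and $P(y\in\mathcal A_u)\le u(y)$.

Passing from $u$ to $e^\delta u$, $\delta>0$, amounts to running further walks at the end. The set increases, and for $y\in B$,
$$(15)\qquad 0\le P(y\in\mathcal A^B_{e^\delta u})-P(y\in\mathcal A_u^B)\le(e^\delta-1)u(y).$$

By (10), we may take $u=G(o)e^s\eta$, for almost every $\omega$ and all $s$. With $\omega$ fixed, define
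$$(16)\qquad Q(\omega,s;k):=P(W_j\in\mathcal A_u\text{ for all }j<k,\ W_k\notin\mathcal A_u).$$

THEOREM 10. *Formula* (16) *defines a depth kernel, and $(D_n)$ follows it. In particular, $\ell(W_{D_n})-\log n$ is tight and satisfies* (7), *where the phase flow is the Krieger flow. It converges in distribution to an absolutely continuous law in type $\mathrm{III}_1$. In type $\mathrm{III}_{e^{-d}}$ its law is asymptotically $d$-periodic in $\log n$.*

PROOF. Put $r=\log n$.

*Step 1: tightness.* We have $P(y\in A_n)\le nF(y)$, and $W$ is independent of $A_n$. Hence $P(D_n>N_{r+K})\le e^{-K}$.

For the other direction, $D_m$ is nondecreasing in $m$, and $W_{D_m}$ has the law of the $(m+1)$st occupied site. Together with (11) this gives
$$P(D_n<N_{r-K})\le\frac1n\sum_{m<n}P(\ell(W_{D_m})\le r-K)\le c_B'e^{-K}+\frac1n\sum_{m<n}P(W_{D_m}\notin\mathsf L_B).$$
Every site is eventually occupied, so $D_m\to\infty$. The last average is therefore small if $B$ and then $n$ are large. With Lemma 1(c), $D_n-N_r$ is tight.

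*Step 2: locality.* Put $x:=W_N$, fix $b\in\Gamma$ and let $y:=xb$. We claim that
$$(17)\qquad \lim_{B\uparrow\Gamma}\limsup_nP\big(y\in A_n^{(xB)^c}\setminus A_n\big)=0 .$$

Let $\varepsilon>0$ and $S:=\mathsf L_{B_0}\cap\mathsf R_{B_0}\cap\{|\ell-r|\le K\}$. For each fixed $j$, $\limsup_nP(W_{N+j}\notin S)$ is small if $B_0$ and $K$ are large. For $\mathsf R_{B_0}$ this uses $\inf\eta=0$, (10) and Lemma 1(b). By the Markov property, $P(y\notin S)\,\mu^{*j}(b)\le P(W_{N+j}\notin S)$. Using Step 1 as well, we can fix $B_0$ and $K$ such that, for large $n$,
$$P(y\notin S)\le\varepsilon,\qquad E|A_n\setminus S|=\sum_{m<n}P(W_{D_m}\notin S)\le\varepsilon n .$$

Let $\Lambda\ni o$ be finite. Call a path *spread* if it visits two sites $v,w\in S$ with $v^{-1}w\notin\Lambda$. By Lemmas 7 and 1(b), this has small probability when $\Lambda$ is large. Let $H$ consist of $S^c$ and all sites visited by spread paths among the $n$ paths. By Lemma 6 and the Cauchy–Schwarz inequality, we can fix $\Lambda$ such that $E|S\cap H|\le\varepsilon n$ for large $n$.

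The set $A_n^H\setminus H$ has at most $n$ elements and contains $A_n\setminus H$. It therefore has at most $|A_n\cap H|$ elements outside $A_n$. Consequently,
$$E|(S\cap A_n^H)\setminus A_n|\le E|S\cap H|+E|A_n\cap H|\le3\varepsilon n .$$
The point $y$ is independent of the $n$ paths. It takes each value with probability at most $1/n$, because $F(x)<1/n$. Thus $P(y\in A_n^H\setminus A_n)\le4\varepsilon$.

Since $A_n^{(xB)^c}\subset A_n^{H\cup(xB)^c}$, it remains to compare the processes started from $H$ and from $H\cup(xB)^c$. Call a site a discrepancy if it is vacant in the first process and occupied in the second. A discrepancy $y_i\in xB$ was filled in the second process by some path. In the first process that path must have stopped earlier, at a site $y_{i+1}$ that was a discrepancy just before the path was run. Discrepancies lie outside $H$. So they lie in $S$, the path is not spread, and $y_i^{-1}y_{i+1}\in\Lambda$.

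Suppose that $B\supset b\Lambda^k$ and that $y_0=y$ is a discrepancy at time $n$. Then there are indices $m_1>\dots>m_k$ and sites $y_0,\dots,y_{k-1}\in S$, with successive quotients in $\Lambda$, such that path $m_i$ visits $y_{i-1}$. The probability of this is at most
$$\binom nk|\Lambda|^k\Big(\frac{e^K}n\Big)^k\le\frac{(|\Lambda|e^K)^k}{k!}.$$
Letting $k\to\infty$ and then $\varepsilon\to0$ proves (17).

*Step 3: the kernel.* Put
$$\chi_{m,k}(\omega,s):=P(W_j\in\mathcal A_u\text{ for }-m\le j\le k),\qquad u=G(o)e^s\eta .$$
By (15), this is nonincreasing and continuous in $s$, and the corresponding probabilities for $\mathcal A_u^B$ converge to it locally uniformly in $s$. By (10) and Lemma 1,
$$nG(W_Ny)-G(o)e^{-O_r}\,\eta(y)\circ\sigma^N\to0\quad\text{in probability, for every }y\in\Gamma.$$
The elements $W_j\circ\sigma^N$ are tight in $\Gamma$. Combining (14), (17) and Lemma 1(b), we obtain
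$$(18)\qquad P(W_{N+j}\in A_n\text{ for }-m\le j\le k\mid\omega)-\chi_{m,k}(\sigma^N\omega,-O_r)\to0$$
in probability.

Let $\chi_k:=\lim_m\chi_{m,k}$ and $\theta:=\lim_{k\to-\infty}\chi_k$. The function $\theta$ is constant on classes and nonincreasing along orbits. By invariance of $\lambda$ and ergodicity, it equals a constant for almost every $\omega$ and all $s$. From (18),
$$P(D_n>N+k)\le E\chi_{m,k}(\sigma^N\omega,-K)+P(O_r>K)+o(1).$$
As $m\to\infty$, $(\chi_{m,k}(\cdot,-K)-\theta)^+\to0$. Lemma 1 therefore gives $\limsup_nP(D_n>N+k)\le\theta$ for every $k$. By Step 1, $\theta=1$.

Now $0\le\chi_{m,k}-\chi_k\le1-\chi_{-m}$, and the right side tends to $0$ uniformly for $s$ bounded above. Hence $\chi_k$ is continuous in $s$. By (18), Step 1 and Lemma 1(b),
$$P(D_n>N+k\mid\omega)-\chi_k(\sigma^N\omega,-O_r)\to0\quad\text{in probability}.$$
Also, $\chi_k\le u(W_k)=G(o)e^{s-J_k}\to0$ as $k\to\infty$. So $Q(\cdot,\cdot\,;k)=\chi_{k-1}-\chi_k$ is a depth kernel, and $(D_n)$ follows it. The remaining assertions come from Corollary 3 and Lemma 8. □

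Counting chains with decreasing indices, as in Step 2, is a familiar device for random sequential processes; see, for example, [18].

The closest earlier result is the shape theorem of Blachère and Brofferio [2] for symmetric walks with bounded steps on groups of exponential growth. It places the cluster between two Green balls, with errors of order $\log R$ and $\sqrt R$ at radius $R$. These errors concern the extreme points of the cluster, and their orders are attained on trees. Theorem 10 shows that the error at the newly occupied site is of order $1$, and it describes its law. The assumption $h>0$ cannot simply be dropped: for simple random walk on $\mathbb Z^3$, the shape theorem of [16] shows that (1) tends to $-\infty$.
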